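\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{TheoremD}{Theorem D}
\newtheorem*{TheoremE}{Theorem E}
\newtheorem*{TheoremF}{Theorem F}
\numberwithin{equation}{section}
\def\dimH{\dim_{\mathrm H}}
\def\dimB{\dim_{\mathrm B}}
\def\udimB{\overline{\dim}_{\mathrm B}}
\def\htop{h_{\mathrm{top}}}
\def\e{\epsilon}
\def\E{\mathcal E}

\begin{document}

\title{Supadditive Pressure and the Dimension of Dissipative Attractors without Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\footnotetext{2020 {\it Mathematics Subject Classification}: 37C45, 37D35, 37D45, 37E30}
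\maketitle

\begin{center}
\begin{minipage}{120mm}
{\small {\bf Abstract.} This paper proves Bowen's dimension formula for smooth dissipative systems without any assumption of hyperbolicity. Let $K$ be an invariant continuum of a $C^\infty$ surface diffeomorphism $f$ which contracts area along $K$. We show that the Hausdorff and box dimensions of $K$ both equal $1+\delta$, where $\delta$ is the zero of the supadditive pressure of $\{t\log m(Df^n)\}$. In particular, $K$ has dimension greater than one exactly when it carries positive entropy. For an attractor of positive entropy of a dissipative three-dimensional flow, both dimensions equal $2+\delta$. On surfaces, $\delta$ is realized by an ergodic measure and, for attractors, depends continuously on the map. The surface theorem fails in every finite smoothness class. As applications, we obtain dimension formulas for the attractors of the H\'enon maps and of the Lorenz equations.}
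\end{minipage}
\end{center}

\vskip0.5cm
{\small{\bf Key words and phrases.} \ supadditive pressure, Bowen's equation, Hausdorff dimension, box dimension, H\'enon attractor, Lorenz attractor.}
\vskip0.5cm

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The use of pressure to compute dimension goes back to Bowen's work on quasicircles (\cite{bo}). McCluskey and Manning (\cite{mm}) extended it to hyperbolic sets of surface diffeomorphisms. For a nontrivial hyperbolic attractor their result gives the Hausdorff dimension $1+\delta$, where $\delta$ is the zero of the pressure of $t\log\|Df|_{E^s}\|$. The box dimension has the same value, and this value varies continuously with the map (\cite{pv}).

If the derivative is not conformal and has no continuous invariant splitting, then the relevant potentials are not additive. Ban, Cao and Hu (\cite{bch}) obtained Bowen's formula for average conformal repellers. In \cite{chz}, Cao, Hu and Zhao developed the measure-theoretic pressure of subadditive and supadditive potentials. They showed that it is the sum of the entropy and the growth rate of the potential, and they found an ergodic measure of maximal dimension on each average conformal repeller. For general repellers, a supadditive pressure bounds the dimension from below (Cao, Pesin and Zhao \cite{cpz}) and a subadditive pressure bounds it from above (Feng and Simon \cite{fs}). Recently Li, Pan, Tong and Xu (\cite{lptx}) proved that the upper bound is attained by generic surface repellers. All these results require uniform expansion.

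The standard examples of strange attractors, such as those of H\'enon and Lorenz, are not uniformly hyperbolic, and much less is known about their dimensions. The theorem of Douady and Oesterl\'e (\cite{do}), extended to box dimension by Hunt (\cite{hunt}), gives an upper bound which is not sharp even for hyperbolic attractors. Young's formula (\cite{young}) gives the dimensions of individual invariant measures on surfaces. Geometric Lorenz attractors are known to have dimension greater than two (\cite{mpr}). Formulas of Bowen's type have been applied to such attractors in the physics literature since the 1980s (\cite{gbp,goy}). To our knowledge they have not been proved for H\'enon attractors, even at the parameters of Benedicks and Carleson (\cite{bc}), and it has not been known whether the Hausdorff and box dimensions of these sets agree.

In this paper we show that hyperbolicity is not needed. Bowen's formula holds for \emph{every} invariant continuum on which a $C^\infty$ surface diffeomorphism is dissipative. It also holds for every attractor of positive entropy of a dissipative $C^\infty$ flow in dimension three. Homoclinic tangencies, infinitely many sinks, zero Lyapunov exponents and equilibria are all allowed. The pressure in the formula is the supremum of the supadditive measure-theoretic pressures of \cite{chz}.

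The main difficulty is the upper bound. Near a tangency, the expansion gained along one part of an orbit can be lost along the next. The expansion seen in finite time may then be far smaller than the Lyapunov exponent of the empirical measure. We show that no entropy is produced while the expansion stays below its previous maximum. This idea is taken from the neutral blocks of Buzzi, Crovisier and Sarig (\cite{bcs}) and the geometric times of Burguet (\cite{bur}), both of which rest on Yomdin's theory (\cite{yom}). Here it is turned into a weighted estimate for the length of curves (Proposition~\ref{curves}), in the spirit of Kozlovski's integral formula for entropy (\cite{koz}). A distortion estimate for cubes converts this into a bound for the box dimension. For the lower bound we find stable or unstable subcontinua through typical points, adapting an argument from the theory of expansive homeomorphisms (see \cite{kato}).

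The definitions and main results are in Section 2. Section 3 contains the upper estimate, Theorem C. In Section 4 we establish the lower estimate and prove Theorems A, B and D. Section 5 treats the H\'enon maps and the Lorenz equations in Theorems E and F.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $f$ be a $C^\infty$ diffeomorphism of a closed Riemannian manifold $M$ of dimension $d$. Let $Y\subset M$ be a nonempty compact set with $f^{-1}(Y)\subset Y$. We call $Y$ \emph{invariant} if $f(Y)=Y$. We write $\E(f|_Y)$ for the set of ergodic measures with $\mu(Y)=1$, and $\lambda^-(\mu)$, $\lambda^+(\mu)$ for the smallest and largest Lyapunov exponents of $\mu$.

\begin{definition}
The map $f$ is \emph{dissipative} on $Y$ if $\int\log|\det Df|\,\mathrm d\mu<0$ for every $\mu\in\E(f|_Y)$.
\end{definition}

In this case $|\det Df^{-n_0}|>1$ on $Y$ for some $n_0$. Otherwise a limit of empirical measures along backward orbits would contradict the definition. Hence there are $c,C>0$ such that
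\begin{equation}\label{growth}
\|Df^{-n}(y)\|\geq C^{-1}e^{cn}\quad\text{for all } y\in Y,\ n\geq0 .
\end{equation}

Let $m(A)=\|A^{-1}\|^{-1}$ be the minimal norm. The sequence $\Phi=\{\log m(Df^n)\}_{n\ge1}$ is a supadditive potential, and its growth rate for an ergodic measure $\mu$ is $\lambda^-(\mu)$. By \cite[Theorem C]{chz}, the supadditive measure-theoretic pressure of $t\Phi$ is $P_\mu(f,t\Phi)=h_\mu(f)+t\lambda^-(\mu)$ for $t\ge0$.

\begin{definition}
Let $f$ be dissipative on $Y$. For $t\geq0$, put
\[
P_Y(t)=\sup_{\mu\in\E(f|_Y)}P_\mu(f,t\Phi)=\sup_{\mu\in\E(f|_Y)}\{h_\mu(f)+t\lambda^-(\mu)\}.
\]
We denote by $\delta(Y)$ the root of \emph{Bowen's equation} $P_Y(t)=0$.
\end{definition}

By \eqref{growth}, $\lambda^-(\mu)\le-c$ for all $\mu\in\E(f|_Y)$. So the root exists, is unique, and is given by
\begin{equation}\label{delta}
\delta(Y)=\sup_{\mu\in\E(f|_Y)}\frac{h_\mu(f)}{|\lambda^-(\mu)|}.
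\end{equation}
It does not change if $f$ is replaced by a positive iterate.

We write $\dimH$, $\udimB$ and $\dimB$ for the Hausdorff, upper box and box dimensions. A \emph{continuum} is a compact connected set with more than one point.

\begin{TheoremA}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface. Let $K$ be an invariant continuum or, more generally, an infinite compact invariant set with finitely many connected components. If $f$ is dissipative on $K$, then the box dimension of $K$ exists and
\[
\dimH K=\dimB K=1+\delta(K).
\]
In particular, $\dimH K>1$ if and only if $\htop(f|_K)>0$.
\end{TheoremA}

\begin{remark}\label{attr}
Suppose that $N$ is a compact surface with boundary and $f(N)\subset\operatorname{int}N$. The attractor $K=\bigcap_{n\geq0}f^n(N)$ has no more components than $N$. So, if $f$ is dissipative on $K$, either $K$ is finite or Theorem A applies. The theorem also applies to closures of unstable manifolds and to Birkhoff attractors. These sets need not be locally maximal.
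\end{remark}

\begin{remark}
By Ruelle's inequality, $h_\mu(f)\le\lambda^+(\mu)$ whenever the entropy is positive. Replacing $h_\mu(f)$ by $\max\{\lambda^+(\mu),0\}$ in \eqref{delta} gives the upper bound of \cite{do,hunt}.
\end{remark}

The next theorem covers flows as well. Let $(f^t)$ denote either the iterates of a diffeomorphism ($t\in\mathbb Z$) or a flow ($t\in\mathbb R$), and put $f=f^1$. A compact set $N$ is an \emph{isolating neighborhood} if $K=\bigcap_t f^t(N)$ lies in the interior of $N$. The \emph{local unstable set} of $K$ is
\[
W^u(K,N)=\{x: f^{-t}x\in N\ \text{for all}\ t\geq0\}.
\]
If $f^t(N)\subset N$ for $t\ge0$, then $K$ is an attractor and $W^u(K,N)=K$.

\begin{TheoremB}
Let $(f^t)$ be a $C^\infty$ diffeomorphism with $d=2$, or a $C^\infty$ flow with $d=3$. Let $N$ be an isolating neighborhood of $K\ne\emptyset$, and suppose that $f$ is dissipative on $K$. If $\htop(f|_K)>0$, then
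\[
\dimH W^u(K,N)=\dimB W^u(K,N)=d-1+\delta(K).
\]
If $\htop(f|_K)=0$, then $\udimB W^u(K,N)\leq d-1$.
\end{TheoremB}

The upper bounds in both theorems come from the following result. It holds in every dimension and requires no connectedness or local maximality.

\begin{TheoremC}
Let $f$ be a $C^\infty$ diffeomorphism which is dissipative on a compact set $Y$ with $f^{-1}(Y)\subset Y$. Suppose that each $\mu\in\E(f|_Y)$ of positive entropy has exactly one negative Lyapunov exponent, counted with multiplicity. Then
\[
\udimB Y\leq d-1+\delta(Y).
\]
\end{TheoremC}

\begin{remark}\label{onenegative}
The assumption on the exponents always holds for surface diffeomorphisms and for time-one maps of three-dimensional flows. Indeed, if $h_\mu(f)>0$, then Ruelle's inequality for $f$ and $f^{-1}$ gives a positive and a negative exponent. For a flow, the vector field is nonzero $\mu$-almost everywhere and has exponent zero.
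\end{remark}

On surfaces, the continuity theorem of \cite{bcs} for Lyapunov exponents gives further information about $\delta$. For a closely related existence result, see \cite{buz}.

\begin{TheoremD}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface which is dissipative on a compact invariant set $K$.
\begin{enumerate}
\item[(i)] There is $\mu\in\E(f|_K)$ with $\delta(K)=h_\mu(f)/|\lambda^-(\mu)|$.
\item[(ii)] Suppose that $N$ is an isolating neighborhood of $K$. For $\tilde f$ near $f$, put $K(\tilde f)=\bigcap_{n\in\mathbb Z}\tilde f^n(N)$. Then $\tilde f\mapsto\delta(K(\tilde f))$ is continuous at $f$ in the $C^\infty$ topology, with the convention $\delta(\emptyset)=0$.
\end{enumerate}
\end{TheoremD}

\begin{remark}
A measure of positive entropy on a surface has dimension $h_\mu(f)/\lambda^+(\mu)+h_\mu(f)/|\lambda^-(\mu)|$ by \cite{young}. In the setting of Theorem A, it therefore has the full dimension of $K$ exactly when it attains \eqref{delta} and satisfies the entropy formula $h_\mu(f)=\lambda^+(\mu)$. Our results concern the attractor as a set. They do not assert the existence of an SRB measure.
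\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper estimate for the box dimension}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We embed $M$ in a Euclidean space and use the induced metric. This changes neither dimensions nor exponents. Maps into $M$ are differentiated as vector-valued maps.

In this section $g$ is a $C^\infty$ diffeomorphism of $M$, which will be an iterate of $f^{-1}$. We extend $g$ to a neighborhood of $M$ by composing with the nearest point projection. At points of $M$, the derivative of the extension is bounded by
\[
\Lambda=\max\{1,\sup_M\|Dg\|\}.
\]
Let $Y$ be compact with $g(Y)\subset Y$, and let $\delta\in[0,1]$ satisfy
\begin{equation}\label{H}
h_\mu(g)\leq\delta\lambda\quad\text{for all }\mu\in\E(g|_Y)\text{ and all positive exponents $\lambda$ of }(g,\mu).
\end{equation}
Fix an integer $p\geq2$. The symbol $C_p$ denotes constants, at least $1$, which depend \emph{only on $p$}. Constants denoted by $C$ may also depend on $g$ and the other fixed data.

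\begin{proposition}\label{curves}
There is a neighborhood $V$ of $Y$ with the following property. For an immersed $C^p$ curve $\sigma:[0,1]\to M$, put
\[
T_n=\{t: g^j\sigma(t)\in V\ \text{for}\ 0\le j\le n\},\qquad
R_n(t)=\max_{0\le j\le n}\frac{|(g^j\sigma)'(t)|}{|\sigma'(t)|}.
\]
Then for all $n\geq1$,
\[
\int_{T_n}|(g^n\sigma)'(t)|\,R_n(t)^{-\delta}\,\mathrm dt\leq C\,(C_p\Lambda^{1/p})^n,
\]
where $C$ depends on $\sigma$ only through an upper bound for its first $p$ derivatives.
\end{proposition}

We first deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem C]
Put $g=f^{-1}$ and $\delta=\delta(Y)$. The assumption on the exponents gives \eqref{H}. Together with Ruelle's inequality for $g$, it also gives $\delta\le1$.

Cover $M$ by the images of finitely many $C^\infty$ embeddings $\psi:[0,1]^d\to M$, and fix one of them. Let $r$ be small with $1/r\in\mathbb N$, and divide $[0,1]^d$ into cubes of side $r$. Let $\mathcal Q_r$ be the family of those cubes $Q$ for which $\psi(Q)$ meets $Y$. It suffices to estimate $\#\mathcal Q_r$.

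For $Q\in\mathcal Q_r$, let $\theta_Q$ be the homothety from $[0,1]^d$ onto $Q$, and put $u_j=g^j\psi\theta_Q$. Choose $0<\eta\leq1/\Lambda$ so that $V$ contains the closed $\sqrt d\Lambda\eta$-neighborhood of $Y$. Let $n=n(Q)$ be the least integer with $\sup\|Du_n\|>\eta$. For small $r$ we have $n\geq1$. Applying \eqref{growth} at a point of $\psi(Q)\cap Y$ gives
\begin{equation}\label{nr}
n(Q)\leq c^{-1}\log(1/r)+C .
\end{equation}
For $0\le j\leq n$ we have $\|Du_j\|\leq\Lambda\eta\leq1$. The image of $u_j$ meets $Y$, so it is contained in $V$.

There is an index $i=i(Q)$ such that $|\partial_iu_n|>\eta/\sqrt d$ at some point. By Lemma~\ref{distortion} below, $|\partial_iu_n|\geq\eta/(2\sqrt d)$ on a subcube of side at least $C^{-1}(2\Lambda)^{-n/(p-1)}$. Its image $Q'\subset Q$ under $\theta_Q$ has volume at least $C^{-1}r^d(2\Lambda)^{-dn/(p-1)}$. On $Q'$ we have
\[
|\partial_i(g^n\psi)|\geq C^{-1}r^{-1},\qquad \max_{0\le j\le n}|\partial_i(g^j\psi)|\leq r^{-1}.
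\]
Apply Proposition~\ref{curves} to the restrictions of $\psi$ to the lines parallel to the $i$-th axis. The points of $Q'$ belong to the corresponding sets $T_n$, and at these points the integrand is at least $C^{-1}r^{\delta-1}$. The cubes $Q'$ have disjoint interiors, so Fubini's theorem gives
\[
\#\{Q: n(Q)=n,\ i(Q)=i\}\cdot r^{d+\delta-1}(2\Lambda)^{-dn/(p-1)}\leq C(C_p\Lambda^{1/p})^n .
\]
Summing over $i$ and over the values of $n$ allowed by \eqref{nr}, we obtain
\begin{equation}\label{witherror}
\udimB Y\leq d-1+\delta+\frac1c\Bigl(\log(2^dC_p)+\frac{d+1}{p-1}\log\Lambda\Bigr).
\end{equation}

Now repeat the argument with $g^q$ in place of $g$. The numbers $\delta$ and $C_p$ are unchanged, $c$ is replaced by $qc$, and $\Lambda$ by a number at most $\Lambda^q$. Letting $q\to\infty$ and then $p\to\infty$ removes the last term of \eqref{witherror}.
\end{proof}

\begin{lemma}\label{distortion}
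Let $u_0:[0,1]^d\to M$ be a $C^p$ map and $u_j=g^ju_0$. If $\|Du_j\|\leq1$ for $0\le j\le n$, then $\|D^2u_n\|\leq C(2\Lambda)^{n/(p-1)}$. Here $C$ depends on $u_0$ only through an upper bound for $\|D^pu_0\|$.
\end{lemma}

\begin{proof}
Put $B_j=1+\sup\|D^pu_j\|$. The Landau--Kolmogorov interpolation inequality on the cube, applied to $Du_j$, gives
\begin{equation}\label{LK}
\|D^ku_j\|\leq CB_j^{(k-1)/(p-1)},\qquad 1\leq k\leq p,\quad 0\le j\le n .
\end{equation}
By the chain rule, $D^pu_{j+1}$ is the sum of $Dg(u_j)D^pu_j$ and of terms
\[
D^lg(u_j)(D^{k_1}u_j,\dots,D^{k_l}u_j),\qquad l\geq2,\quad k_1+\dots+k_l=p .
\]
By \eqref{LK}, each of the latter is at most $CB_j^{(p-2)/(p-1)}$. This exponent is less than one, so $B_{j+1}\leq2\Lambda B_j+C$. Thus $B_n\leq C(2\Lambda)^n$, and the lemma follows from \eqref{LK} with $k=2$.
\end{proof}

To prove Proposition~\ref{curves} we need some notation. Let $\pi:SM\to M$ be the unit tangent bundle, and let $\hat g$ be the map induced by $g$ on $SM$. Put
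\[
\varphi(x,v)=\log|D_xg\,v|-\log2,\qquad S_k(y)=\sum_{j=0}^{k-1}\varphi(\hat g^jy),
\]
and fix an integer $A\geq\max\{1,\sup|\varphi|,\htop(g)\}$.

\begin{definition}
An integer $k\geq0$ is a \emph{record} of $y\in SM$ if $S_k(y)\geq S_j(y)$ for all $0\le j\le k$. Given integers $1\le\ell\le L$, define
\begin{gather*}
b(y)=\#\{1\le j\le L:\ y\text{ has no record in }[j,j+\ell]\cap[1,L]\},\\
w(y)=\exp\bigl(-\delta S_L(y)-2Ab(y)\bigr).
\end{gather*}
A curve $\gamma:[0,1]\to M$ is \emph{$\e$-bounded} if $|\gamma^{(k)}|\leq\e$ for $1\leq k\leq p$.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{curves}]
Let $\e>0$ and $\Delta=C_p\Lambda^{1/p}$ be given by Lemma~\ref{reparam} below.

\smallskip
\emph{Step 1. Choice of scales.}
Put $\ell_1=1$. For $i=1,\dots,A$, apply Lemma~\ref{labels} below with $\ell=\ell_i$. It gives a neighborhood $V_i$, a length $L_i\geq A\ell_i$ and a set of labels. Then put $\ell_{i+1}=AL_i$. Finally let $V=\bigcap_iV_i$.

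After cutting $\sigma$ into boundedly many pieces, we may assume that it is $\e$-bounded. We may also assume that $n$ is a multiple of $L_*=L_1\cdots L_A$. Indeed, rounding $n$ down to such a multiple enlarges $T_n$, does not increase $R_n$, and costs a factor of at most $\Lambda^{L_*}$ in the derivative.

\smallskip
\emph{Step 2. Division of $T_n$ into classes.}
For $t\in T_n$, let $y=y(t)\in SM$ be the unit tangent vector of $\sigma$ at $t$. A \emph{gap} is a maximal interval of integers in $[1,n]$ containing no record of $y$. Its length is its cardinality. The $A$ intervals $(\ell_i,\ell_{i+1}]$ are disjoint, so we can choose $i\le A$ such that
\begin{equation}\label{medium}
\text{the gaps with length in $(\ell_i,\ell_{i+1}]$ have total length at most $n/A$.}
\end{equation}
Write $\ell=\ell_i$ and $L=L_i$. Divide $[1,n]$ into the blocks $I_k=(kL,(k+1)L]$, $0\le k<n/L$. Call $I_k$ \emph{active} if it contains a record of $y$. For each active block, let $z_k$ be the label of $y_k=\hat g^{kL}y$.

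The \emph{class} of $t$ consists of the index $i$, the set of active blocks, and the labels of these blocks. Its \emph{weight} is $W=\prod2w(z_k)$, the product being over the active blocks. By Lemma~\ref{labels}, the sum of the weights of all classes is at most
\begin{equation}\label{totalweight}
\sum_{i=1}^A(1+2e^{2L_i})^{n/L_i}\leq Ae^{4n}.
\end{equation}

\smallskip
\emph{Step 3. If $t$ lies in a class of weight $W$, then}
\begin{equation}\label{weight}
R_n(t)^{-\delta}\leq e^{14n}W .
\end{equation}
Let $\beta_k$ be the number of $j\in I_k$ such that $y$ has no record in $[j,j+\ell]\cap I_k$. If $kL+j\in I_k$ is a record of $y$, then $j$ is a record of $y_k$. Hence $b(y_k)\leq\beta_k$.

A time counted by $\beta_k$ is either one of the last $\ell$ times of $I_k$, or it lies in a gap longer than $\ell$. There are at most $n/(AL)$ gaps longer than $\ell_{i+1}=AL$. Each of them meets at most two active blocks, because such a block must contain the time just before or just after the gap. Using \eqref{medium}, we get
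\begin{equation}\label{beta}
\sum_{k\ \mathrm{active}}\beta_k\leq\frac{\ell n}L+\frac nA+2L\,\frac n{AL}\leq\frac{4n}A .
\end{equation}

Write $S_j=S_j(y)$ and $\bar S_j=\max_{0\le j'\le j}S_{j'}$. Let $I_k$ be active, put $s=kL$, and let $s+l$ be the first record in $I_k$. Then $l\leq\ell+1+\beta_k$, and
\[
\bar S_s-S_s\leq S_{s+l}-S_s\leq Al .
\]
It follows that
\[
S_L(y_k)=S_{s+L}-S_s\leq\bar S_{s+L}-\bar S_s+A(\ell+1+\beta_k).
\]
The sequence $\bar S_j$ is nondecreasing, with $\bar S_0=0$ and $\bar S_n\leq\log R_n(t)$. Also $A(\ell+1)\le2L$. Summing over the active blocks and using \eqref{beta} gives
\[
\sum_{k\ \mathrm{active}}S_L(y_k)\leq\log R_n(t)+6n,\qquad \sum_{k\ \mathrm{active}}2Ab(y_k)\leq8n .
\]
Since $0\le\delta\leq1$ and $w(y_k)\leq2w(z_k)$, this proves \eqref{weight}.

\smallskip
\emph{Step 4. The points of one class are covered by intervals whose images under $g^n\sigma$ have total length at most $\e\Delta^n$.}

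Let $F\subset T_n$ be the set of points in the class. We construct families $\Theta_j$ of affine maps $[0,1]\to[0,1]$, starting with $\Theta_0=\{\mathrm{id}\}$, such that:
\begin{itemize}
\item $\#\Theta_j\leq\Delta^j$, and the images of the maps in $\Theta_j$ cover $F$;
\item $g^j\sigma\theta$ is $\e$-bounded for each $\theta\in\Theta_j$;
\item for $j\ge1$, each map in $\Theta_j$ has the form $\theta\vartheta$, where $\theta\in\Theta_{j-1}$ and $\vartheta:[0,1]\to[0,1]$ is affine with $|\vartheta'|\leq1/2$.
\end{itemize}
Let $\theta\in\Theta_{j-1}$ and $\gamma=g^{j-1}\sigma\theta$.

Suppose that $j$ lies in an active block $I_k$. By the choice of labels, $g\gamma$ maps $\theta^{-1}F$ into the closed $\e$-ball around $g^{j-kL}\pi z_k$. This point depends only on $j$ and the class.

Suppose that $j$ lies in a block which is not active. Take $t=\theta(s)\in F$, and let $k<j$ be the last record of $y(t)$ before $j$. It exists because $0$ is a record. Since $j$ is not a record, $S_j\leq S_k$, that is,
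\[
|(g^j\sigma)'(t)|\leq2^{j-k}|(g^k\sigma)'(t)|.
\]
Let $\theta_k\in\Theta_k$ be the ancestor of $\theta$. Then $|\theta'|\leq2^{-(j-1-k)}|\theta_k'|$ and $|(g^k\sigma)'(t)|\,|\theta_k'|\leq\e$. Therefore $|(g\gamma)'(s)|\leq2\e$ for all $s\in\theta^{-1}F$.

In both cases, Lemma~\ref{reparam} provides at most $\Delta$ maps $\vartheta$ with the required properties. This completes the construction. An $\e$-bounded curve has length at most $\e$, so Step 4 is proved.

\smallskip
By \eqref{totalweight}, \eqref{weight} and Step 4, the integral in the proposition is at most $A\e(e^{18}\Delta)^n$.
\end{proof}

The next lemma is a simple form of Yomdin's reparametrization lemma. As in \cite{bur}, only affine changes of parameter are used.

\begin{lemma}\label{reparam}
There is $\e=\e(g,p)>0$ with the following property. Let $\gamma$ be an $\e$-bounded curve and $z$ a point. Each of the two sets
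\[
\{s:|g\gamma(s)-z|\leq\e\},\qquad\{s:|(g\gamma)'(s)|\leq2\e\}
\]
is covered by the images of at most $C_p\Lambda^{1/p}$ affine maps $\vartheta:[0,1]\to[0,1]$, such that $|\vartheta'|\leq1/2$ and $g\gamma\vartheta$ is $\e$-bounded. Constant maps are allowed.
\end{lemma}

\begin{proof}
By the chain rule, $|(g\gamma)^{(p)}|\leq\Lambda\e+C\e^2\leq2\Lambda\e$ if $\e$ is small. Cut $[0,1]$ into $\lceil(2\Lambda)^{1/p}\rceil\geq2$ equal intervals. Let $u$ be the restriction of $g\gamma$ to one of them, reparametrized affinely by $[0,1]$. Then $|u^{(p)}|\leq\e$. Its Taylor polynomial $P$ of degree $p-1$ at $0$ satisfies $|u-P|\leq\e$ and $|u'-P'|\leq\e$.

In the new parameter, the two sets are contained in $\{|P-z|^2\leq4\e^2\}$ and $\{|P'|^2\leq9\e^2\}$ respectively. Each of these is a union of at most $2p$ closed intervals. Let $v$ be the restriction of $u$ to such an interval, again reparametrized by $[0,1]$. Then $|v^{(p)}|\leq\e$, and either $|v-z|\leq3\e$ or $|v'|\leq4\e$. In both cases $|v-v(0)|\leq6\e$.

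The Landau--Kolmogorov inequality, applied to the inner products of $v-v(0)$ with unit vectors, gives $|v^{(k)}|\leq C_p\e$ for $1\leq k\leq p$. A final subdivision into $\lceil C_p\rceil$ equal intervals gives $\e$-bounded curves.
\end{proof}

\begin{lemma}\label{labels}
Given $\ell\geq1$ and $\e>0$, there is a neighborhood $V$ of $Y$ such that the following holds for all large $L$. There is a finite set $E\subset SM$ of \emph{labels} with
\[
\sum_{z\in E}w(z)\leq e^{2L},
\]
such that each $y\in SM$ with $g^j\pi y\in V$ for $0\le j\le L$ can be assigned a label $z\in E$ satisfying
\[
w(y)\leq2w(z)\quad\text{and}\quad|g^j\pi y-g^j\pi z|\leq\e\ \text{ for }1\leq j\leq L .
\]
\end{lemma}

\begin{proof}
Given $V$ and $L$, let $Z$ be the set of $y$ to be labelled. Choose $z_1\in Z$ with $2w(z_1)\geq\sup_Zw$. Assign this label to all $y\in Z$ whose base orbit is $\e$-close to that of $z_1$ at times $1,\dots,L$. Remove these points from $Z$ and repeat. The base orbits of the chosen points are $\e$-separated, so the process stops and produces a finite set $E$. It remains to bound the total weight.

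If the lemma fails, we obtain such sets $E_i$ for lengths $L_i\to\infty$ and neighborhoods shrinking to $Y$, with $W_i=\sum_{z\in E_i}w(z)>e^{2L_i}$. Let $\xi_i$ be the probability measure on $E_i$ with masses $w(z)/W_i$. Its Shannon entropy is
\[
H(\xi_i)=\log W_i+\int(\delta S_{L_i}+2Ab)\,\mathrm d\xi_i .
\]
Passing to a subsequence, assume that
\[
\nu_i=\frac1{L_i}\sum_{j=1}^{L_i}\hat g^j_*\xi_i\longrightarrow\nu,\qquad\frac1{L_i}\int b\,\mathrm d\xi_i\longrightarrow\beta .
\]
Then $\nu$ is $\hat g$-invariant, and $\mu=\pi_*\nu$ is supported on $Y$. Since the base orbits are $\e$-separated, Misiurewicz's argument (see the proof of \cite[Theorem 9.10]{wal}) gives $h_\mu(g)\geq\limsup H(\xi_i)/L_i$. Thus
\begin{equation}\label{entlow}
h_\mu(g)\geq2+\delta\int\varphi\,\mathrm d\nu+2A\beta .
\end{equation}

For $q\geq1$, let $F_q$ be the closed set of $y\in SM$ for which there is $k\in\{0,\dots,\ell\}$ with
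\[
\sum_{l=1}^s\varphi(\hat g^{k-l}y)\geq0\quad\text{for all }1\leq s\leq q .
\]
If $q\leq j\leq L_i$ and $j$ is not counted by $b(z)$, then $z$ has a record in $[j,j+\ell]$, and so $\hat g^jz\in F_q$. As $F_q$ is closed, it follows that $\nu(F_q)\geq1-\beta$. The sets $F_q$ decrease, so their intersection $F$ also satisfies $\nu(F)\geq1-\beta$.

For a point of $F$, one value of $k$ works for all $q$. Hence the lower limit of its backward Birkhoff averages of $\varphi$ is nonnegative. An ergodic measure with $\int\varphi<0$ therefore gives zero mass to $F$. Consequently, such measures have total weight at most $\beta$ in the ergodic decomposition of $\nu$.

Let $\nu'$ be an ergodic component of $\nu$. If $\int\varphi\,\mathrm d\nu'\geq0$, then $\int\varphi\,\mathrm d\nu'+\log2$ is a positive Lyapunov exponent of $\pi_*\nu'$, by the theorems of Birkhoff and Oseledec. So \eqref{H} gives
\[
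h_{\pi_*\nu'}(g)\leq\delta\int\varphi\,\mathrm d\nu'+1 .
\]
If $\int\varphi\,\mathrm d\nu'<0$, the choice of $A$ gives $h_{\pi_*\nu'}(g)\leq\delta\int\varphi\,\mathrm d\nu'+2A$. Integrating over the ergodic components, we obtain
\[
h_\mu(g)\leq1+\delta\int\varphi\,\mathrm d\nu+2A\beta ,
\]
which contradicts \eqref{entlow}.
\end{proof}

\begin{remark}\label{finite}
Theorems A and C fail in class $C^k$ for every finite $k$. Start with the time-one map of a gradient flow on a surface which has two area-contracting saddles $P$, $Q$ and a connection from $P$ to $Q$. Let their other unstable separatrices end in sinks. Suppose that the map is $(x,y)\mapsto(\alpha x,\beta y)$ on a chart $[-2,2]^2$ at $Q$, where $0<\beta<1<\alpha$, and that the connection arrives along the positive $y$-axis.

A small $C^k$ perturbation near $(0,1)$ makes $W^u(P)$ contain a graph $x=\e s^{2k+1}\sin(1/s)$, where $s=y-1$ is small. The potential of the gradient flow is still strictly monotone along nonconstant orbits, so every ergodic measure is a point mass. The closure $K$ of $W^u(P)\cup W^u(Q)$ is an invariant continuum on which the map is dissipative, and $\delta(K)=0$.

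After $n$ iterations, the first $J_n\asymp\alpha^{n/(2k+1)}$ oscillations of the graph give arcs crossing $\{0\le x\le1\}$. These arcs lie in horizontal bands at mutual distances at least a constant times $\beta^nJ_n^{-2}$. Counting boxes of this size gives
\[
\udimB K\geq1+\frac{\log\alpha}{(2k+1)\log(1/\beta)+2\log\alpha}>1 .
\]
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower estimate for the Hausdorff dimension}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\operatorname{dist}$ is the Riemannian distance. For a map $g$, let $B_n(x,\rho)$ be the Bowen ball of points $y$ with $\operatorname{dist}(g^jx,g^jy)<\rho$ for $0\le j<n$. Let $\mathcal H^k_\infty$ denote $k$-dimensional Hausdorff content. It is positive on $k$-dimensional $C^1$ discs, and $\mathcal H^1_\infty$ is positive on continua.

\begin{proposition}\label{mass}
Let $g$ be a $C^1$ diffeomorphism of $M$, and let $\mu$ be an ergodic measure with entropy $h>0$ and largest Lyapunov exponent $\chi$. Let $Y\subset M$ and $k\geq1$. Suppose that for each $\rho>0$ there is a set of positive measure of points $x$ which admit a set $\Gamma(x)\subset Y$ with $\mathcal H^k_\infty(\Gamma(x))>0$ and
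\[
\operatorname{dist}(g^jx,g^jy)\leq\rho\quad\text{for all }y\in\Gamma(x),\ j\geq0 .
\]
Then $\dimH Y\geq k+h/\chi$.
\end{proposition}

We give the proof after deriving Theorems A and B.

\begin{proof}[Proof of Theorem A]
Theorem C and Remark~\ref{onenegative} give $\udimB K\leq1+\delta(K)$. Since $K$ contains a continuum, $\dimH K\geq1$. It remains to show that
\begin{equation}\label{lower}
\dimH K\geq1+h_\mu(f)/|\lambda^-(\mu)|
\end{equation}
for each $\mu\in\E(f|_K)$ of positive entropy. We may replace $f$ by an iterate which fixes each component of $K$, and $\mu$ by one of its ergodic components for this iterate. The ratio in \eqref{lower} is unchanged. So we may assume that $K$ is a continuum.

Fix $0<\rho<\operatorname{diam}K$, and let $B(x)$, $x\in X$, be the discs given by Lemma~\ref{boxes} below. For $n\ge1$, let $U_n$ be the set of $x\in X\cap K$ for which some continuum $\Gamma\subset K$ satisfies
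\begin{equation}\label{Un}
x\in\Gamma,\qquad\Gamma\cap\partial B(x)\neq\emptyset,\qquad f^{-j}\Gamma\subset B(f^{-j}x)\ \text{ for }0\leq j\leq n .
\end{equation}
Define $U_n'$ in the same way, with $f$ in place of $f^{-1}$. Both sequences of sets decrease. The sets are projections of Borel subsets of the product of $M$ with the space of compact subsets of $K$. They are therefore analytic, and hence $\mu$-measurable.

Given $x\in X\cap K$, put
\[
D=\bigcap_{|j|\leq n}f^{-j}B(f^jx).
\]
This closed set contains $x$ but does not contain $K$. By the boundary bumping theorem (\cite[Chapter V]{nad}), the component $\Gamma$ of $K\cap D$ through $x$ contains a point $y\in\partial D$. So $f^jy\in\partial B(f^jx)$ for some $|j|\leq n$, and \eqref{isol} forces $|j|=n$.

If $j=n$, then the continuum $f^n\Gamma$ shows that $f^nx\in U_{2n}$. If $j=-n$, then $f^{-n}x\in U'_{2n}$. By invariance of $\mu$,
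\[
\mu(U_{2n})+\mu(U'_{2n})\geq1\quad\text{for every }n .
\]
Hence $\bigcap_nU_n$ or $\bigcap_nU_n'$ has measure at least $1/2$. For $x\in\bigcap_nU_n$, a Hausdorff limit of the corresponding continua satisfies \eqref{Un} for all $n$. This limit has more than one point because $x\notin\partial B(x)$. The same applies to $\bigcap_nU'_n$.

One of the two alternatives occurs for arbitrarily small $\rho$. Thus Proposition~\ref{mass} applies with $Y=K$, $k=1$, and either $g=f^{-1}$ or $g=f$. In the first case it gives \eqref{lower}. In the second it gives $\dimH K\geq1+h_\mu(f)/\lambda^+(\mu)$. This also implies \eqref{lower}, since $\lambda^+(\mu)<|\lambda^-(\mu)|$ by dissipativity.

The last assertion of the theorem follows from \eqref{delta} and the variational principle for entropy.
\end{proof}

\begin{proof}[Proof of Theorem B]
The set $Y=W^u(K,N)$ is compact and satisfies $f^{-1}(Y)\subset Y$. Every invariant measure on $Y$ is carried by $\bigcap_{n\geq0}f^{-n}(Y)=K$. So $f$ is dissipative on $Y$ and $\delta(Y)=\delta(K)$. Both upper bounds now follow from Theorem C and Remark~\ref{onenegative}.

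Let $\mu\in\E(f|_K)$ have positive entropy, and let $\rho$ be small. We use the unstable manifold theorem (\cite{rue}). Through $\mu$-almost every $x$ there passes a $C^1$ arc $W(x)$, tangent at $x$ to the Oseledec direction of $\lambda^+(\mu)$, whose backward iterates shrink exponentially. After shortening the arc, all these iterates have diameter at most $\rho/2$.

If $d=2$, put $\Gamma(x)=W(x)$. For a flow, put
\[
\Gamma(x)=\bigcup_{|t|\leq\tau}f^tW(x),
\]
where $\tau>0$ is so small that no point moves more than $\rho/2$ in time $\tau$. The vector field at $x$ is nonzero and has exponent zero, so it is not tangent to $W(x)$.

In both cases $\Gamma(x)$ contains a $C^1$ disc of dimension $d-1$, and $f^{-j}\Gamma(x)$ stays within $\rho$ of $f^{-j}x\in K$ for all integers $j\geq0$. As $K\subset\operatorname{int}N$, this implies $\Gamma(x)\subset Y$ when $\rho$ is small. Proposition~\ref{mass}, with $g=f^{-1}$, gives $\dimH Y\geq d-1+h_\mu(f)/|\lambda^-(\mu)|$. Taking the supremum over $\mu$ finishes the proof.
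\end{proof}

\begin{proof}[Proof of Proposition~\ref{mass}]
Fix $0<\e<h$. We claim that if $\rho$ is small, then for $\mu$-almost every $x$ there is $C=C(x)$ such that for all $n\geq1$,
\begin{equation}\label{good}
\sup_{y\in B_n(x,2\rho)}\|Dg^n(y)\|\leq Ce^{n(\chi+\e)},\qquad\mu(B_n(x,4\rho))\leq Ce^{-n(h-\e)} .
\end{equation}
For the first inequality, choose $q$ with $\frac1q\int\log\|Dg^q\|\,\mathrm d\mu<\chi+\e/3$. Subadditivity and uniform continuity give
\[
\sup_{y\in B_n(x,2\rho)}\log\|Dg^n(y)\|\leq\sum_{j=0}^{n-1}\frac1q\log\|Dg^q(g^jx)\|+\frac{n\e}3+C
\]
for small $\rho$ (\cite[Lemma 3.2]{chz}), and Birkhoff's theorem applies to the sum. The second inequality follows from the Brin--Katok theorem (\cite{bk}). Here we use that $\liminf_n-\frac1n\log\mu(B_n(x,4\rho))$ does not increase along orbits, and so is constant almost everywhere.

By the hypothesis, there are one constant $C$ and a set $E$ of positive outer measure $\mu^*(E)$ such that each $x\in E$ satisfies \eqref{good} and $\mathcal H^k_\infty(\Gamma(x))\geq1/C$.

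Let $\{U_i\}$ be a countable cover of $Y$ by sets of small positive diameters $r_i$. Let $n_i$ be the largest integer with $Ce^{n_i(\chi+\e)}r_i<\rho$, and put
\[
E_i=\{x\in E:\Gamma(x)\cap U_i\neq\emptyset\}.
\]
Take $x,x'\in E_i$, and join a point of $\Gamma(x)\cap U_i$ to a point of $\Gamma(x')\cap U_i$ by a geodesic $\gamma$ of length at most $r_i$. We show by induction that $g^j\gamma$ has length less than $\rho$ for $0\le j\leq n_i$. If this holds at all times before $j$, then $\gamma\subset B_j(x,2\rho)$, and \eqref{good} gives the bound at time $j$. It follows that $x'\in B_{n_i}(x,4\rho)$.

Thus $E_i$ is contained in an open set $O_i$ with
\[
\mu(O_i)\leq Ce^{-n_i(h-\e)}\leq C'r_i^s,\qquad s=\frac{h-\e}{\chi+\e}.
\]
For $x\in E$, the sets $U_i$ with $x\in E_i$ cover $\Gamma(x)$. Therefore $\sum_ir_i^k\,1_{O_i}\geq1/C$ on $E$. Integrating this measurable function, we get
\[
C'\sum_ir_i^{k+s}\geq\mu^*(E)/C>0 .
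\]
Hence $\dimH Y\geq k+s$. Now let $\e\to0$.
\end{proof}

\begin{lemma}\label{boxes}
Let $d=2$, let $\mu$ be ergodic with $\lambda^-(\mu)<0<\lambda^+(\mu)$, and let $\rho>0$. There are an invariant Borel set $X$ of full measure and a Borel family of closed discs $B(x)$, $x\in X$, of diameter at most $\rho$, such that $x\in\operatorname{int}B(x)$ and
\begin{equation}\label{isol}
B(x)\cap f^{-1}B(fx)\cap fB(f^{-1}x)\subset\operatorname{int}B(x).
\end{equation}
\end{lemma}

\begin{proof}
We use Pesin's Lyapunov charts (\cite[Section S.3]{km}). There is $\lambda>1$ such that, for every small $\e>0$, the following holds on an invariant Borel set $X$ of full measure. There is a Borel family of uniformly Lipschitz charts $\Psi_x$ on squares $[-r(x),r(x)]^2$, with $\Psi_x(0)=x$, $r(x)\le1$ and $e^{-\e}\leq r(fx)/r(x)\leq e^\e$. In these charts $f$ has the form
\[
z\mapsto(a_xz_1,b_xz_2)+\omega_x(z),\qquad|a_x|\geq\lambda,\quad|b_x|\leq\lambda^{-1},\quad|\omega_x(z)|\leq\e|z|,
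\]
where $|\cdot|$ is the maximum norm.

Put $B(x)=\Psi_x([-\theta r(x),\theta r(x)]^2)$ for a small constant $\theta>0$. Suppose that $\Psi_x(z)$ belongs to the left side of \eqref{isol}. Then
\[
|z_1|\leq\lambda^{-1}(e^\e+\e)\,\theta r(x),\qquad|z_2|\leq(\lambda^{-1}+\e)e^\e\,\theta r(x).
\]
Both bounds are smaller than $\theta r(x)$ when $\e$ is small.
\end{proof}

\begin{proof}[Proof of Theorem D]
We use the following theorem of Buzzi, Crovisier and Sarig (\cite{bcs}). Let $g_k\to g$ in the $C^\infty$ topology on a closed surface, and let $\nu_k$ be $g_k$-ergodic measures converging to $\nu$. Suppose that $h_{\nu_k}(g_k)$ and $\lambda^+(g_k,\nu_k)$ have positive limits. Then $\nu=(1-\beta)\mu_0+\beta\mu_1$ for some $\beta\in(0,1]$ and $g$-invariant probability measures $\mu_0,\mu_1$ with
\[
\lim_k\lambda^+(g_k,\nu_k)=\beta\lambda^+(g,\mu_1),\qquad\lim_kh_{\nu_k}(g_k)\leq\beta h_{\mu_1}(g).
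\]
Exponents of non-ergodic measures are understood as averages over the ergodic components.

Let $f_k\to f$, and let $\nu_k$ be $f_k$-ergodic measures converging to a measure $\nu$ on $K$. Suppose that $h_{\nu_k}(f_k)/|\lambda^-(f_k,\nu_k)|\to\delta'>0$. Since $\int\log|\det Df|\,\mathrm d\nu<0$, the exponents $\lambda^-(f_k,\nu_k)$ are eventually negative and bounded away from zero. So the entropies are bounded away from zero too. Along a subsequence, the theorem applies to $g_k=f_k^{-1}$. It gives a measure $\mu_1$ on $K$ with
\begin{equation}\label{usc}
\delta'\,|\lambda^-(\mu_1)|\leq h_{\mu_1}(f)\leq\delta(K)\,|\lambda^-(\mu_1)| ,
\end{equation}
where the second inequality follows from \eqref{delta} by ergodic decomposition.

Part (i) is trivial if $\delta(K)=0$. Otherwise take $f_k=f$ and $\delta'=\delta(K)$. Then equality holds in \eqref{usc}, so almost every ergodic component of $\mu_1$ attains \eqref{delta}.

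For (ii), note that $K(\tilde f)$ lies in any given neighborhood of $K$ once $\tilde f$ is close enough to $f$. In particular, $\tilde f$ is dissipative on it, and \eqref{usc} proves upper semicontinuity.

For lower semicontinuity, take $\mu\in\E(f|_K)$ of positive entropy. By Katok's horseshoe theorem (\cite[Section S.5]{km}; see also \cite[Theorem 3.3]{acw}), there is a horseshoe in $\operatorname{int}N$ whose entropy is arbitrarily close to $h_\mu(f)$, and whose ergodic measures all have exponents arbitrarily close to those of $\mu$. For $\tilde f$ near $f$, its continuation is contained in $K(\tilde f)$. It has the same entropy and nearly the same exponents. Applying \eqref{delta} to its measure of maximal entropy gives
\[
\liminf_{\tilde f\to f}\delta(K(\tilde f))\geq h_\mu(f)/|\lambda^-(\mu)|.
\]
Taking the supremum over $\mu$ completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
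\section{Dimensions of the H\'enon and Lorenz attractors}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now apply the main results to two classical families. The H\'enon maps are the diffeomorphisms
\[
f_{a,b}(x,y)=(1-ax^2+y,\ bx)
\]
of the plane, where we take $a\ne0$ and $0<|b|<1$.

\begin{TheoremE}
Let $K$ be an invariant continuum of $f=f_{a,b}$, and put $H=\htop(f|_K)$. Then
\[
\dimH K=\dimB K=1+\sup_{\mu\in\E(f|_K)}\frac{h_\mu(f)}{\lambda^+(\mu)-\log|b|}\leq1+\frac{H}{H-\log|b|}\leq1+\frac{\log2}{\log2-\log|b|}.
\]
Moreover, let $N\subset\mathbb R^2$ be a compact surface with boundary, and put $K_{a,b}=\bigcap_{n\ge0}f_{a,b}^n(N)$. Then $\max\{1,\dimH K_{a,b}\}$ is continuous on the open set of parameters for which $f_{a,b}(N)\subset\operatorname{int}N$.
\end{TheoremE}

\begin{remark}
This includes the attractors of \cite{bc}. It also includes the attractor in H\'enon's trapping quadrilateral at $a=1.4$, $b=0.3$ (\cite{hen}), for which the last bound is less than $1.366$.
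\end{remark}

The Lorenz equations, with parameters $\sigma,r,\beta>0$, are
\[
\dot x=\sigma(y-x),\qquad\dot y=rx-y-xz,\qquad\dot z=xy-\beta z .
\]
They have an absorbing ellipsoid, and hence a compact global attractor. Let $f$ denote the time-one map.

\begin{TheoremF}
Let $K$ be the global attractor of the Lorenz equations, or any other attractor with a compact trapping region. Put $H=\htop(f|_K)$. If $H=0$, then $\udimB K\leq2$. If $H>0$, then
\[
\dimH K=\dimB K=2+\sup_{\mu}\frac{h_\mu(f)}{\lambda^+(\mu)+\sigma+1+\beta}\leq2+\frac H{H+\sigma+1+\beta},
\]
where the supremum is over the measures $\mu\in\E(f|_K)$ of positive entropy.
\end{TheoremF}

\begin{remark}
At the classical parameters $(\sigma,r,\beta)=(10,28,8/3)$, Tucker (\cite{tuc}) proved that there is a geometric Lorenz attractor. It has positive entropy, so the formula holds both for it and for the global attractor.
\end{remark}

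\begin{proof}[Proof of Theorem E]
The restriction of $f_{a,b}$ to a large disc extends to a $C^\infty$ diffeomorphism of the sphere. Locally in $(a,b)$, the extension can be chosen to depend continuously on the parameters. Since $|\det Df|=|b|$ on the disc, $f$ is dissipative on $K$ and $|\lambda^-(\mu)|=\lambda^+(\mu)-\log|b|$. The two equalities follow from Theorem A.

If $h_\mu(f)>0$, then $\lambda^+(\mu)\geq h_\mu(f)$ by Ruelle's inequality. The function $h\mapsto h/(h-\log|b|)$ is increasing, and $h_\mu(f)\leq H\leq\log2$ by \cite{fm}. This gives the two inequalities.

Finally, Remark~\ref{attr} and Theorem A give $\max\{1,\dimH K_{a,b}\}=1+\delta(K_{a,b})$, whether $K_{a,b}$ is finite or not. This is continuous by Theorem D.
\end{proof}

\begin{proof}[Proof of Theorem F]
Cut off the vector field outside a large ball and regard it as a $C^\infty$ field on the three-sphere. Near $K$ its divergence is $-(\sigma+1+\beta)$, so $f$ is dissipative on $K$. By Remark~\ref{onenegative}, the middle exponent of a measure of positive entropy is zero. Hence $|\lambda^-(\mu)|=\lambda^+(\mu)+\sigma+1+\beta$ for such a measure. The assertions now follow from Theorem B and Ruelle's inequality.
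\end{proof}

\begin{thebibliography}{99}

\bibitem{acw} A. Avila, S. Crovisier and A. Wilkinson,
$C^1$ density of stable ergodicity,
{\it Adv. Math.}, {\bf 379} (2021), 107496.

\bibitem{bch} J. Ban, Y. Cao and H. Hu,
The dimensions of a non-conformal repeller and an average conformal repeller,
{\it Trans. Amer. Math. Soc.}, {\bf 362} (2010), 727--751.

\bibitem{bc} M. Benedicks and L. Carleson,
The dynamics of the H\'enon map,
{\it Ann. of Math.}, {\bf 133} (1991), 73--169.

\bibitem{bo} R. Bowen,
Hausdorff dimension of quasi-circles,
{\it Publ. Math. Inst. Hautes \'Etudes Sci.}, {\bf 50} (1979), 11--25.

\bibitem{bk} M. Brin and A. Katok,
On local entropy,
{\it Lecture Notes in Math.}, 1007, Springer, 1983, 30--38.

\bibitem{bur} D. Burguet,
SRB measures for $C^\infty$ surface diffeomorphisms,
{\it Invent. Math.}, {\bf 235} (2024), 1019--1062.

\bibitem{buz} J. Buzzi,
Discontinuity of Lyapunov exponents vs entropy for smooth surface diffeomorphisms,
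arXiv:2606.30956.

\bibitem{bcs} J. Buzzi, S. Crovisier and O. Sarig,
Continuity properties of Lyapunov exponents for surface diffeomorphisms,
{\it Invent. Math.}, {\bf 230} (2022), 767--849.

\bibitem{chz} Y. Cao, H. Hu and Y. Zhao,
Nonadditive measure-theoretic pressure and applications to dimensions of an ergodic measure,
{\it Ergodic Theory Dynam. Systems}, {\bf 33} (2013), 831--850. Statement numbers refer to the arXiv version.

\bibitem{cpz} Y. Cao, Ya. Pesin and Y. Zhao,
Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure,
{\it Geom. Funct. Anal.}, {\bf 29} (2019), 1325--1368.

\bibitem{do} A. Douady and J. Oesterl\'e,
Dimension de Hausdorff des attracteurs,
{\it C. R. Acad. Sci. Paris}, {\bf 290} (1980), 1135--1138.

\bibitem{fs} D.-J. Feng and K. Simon,
Dimension estimates for $C^1$ iterated function systems and repellers. Part I,
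{\it Ergodic Theory Dynam. Systems}, {\bf 43} (2023), 2673--2706.

\bibitem{fm} S. Friedland and J. Milnor,
Dynamical properties of plane polynomial automorphisms,
{\it Ergodic Theory Dynam. Systems}, {\bf 9} (1989), 67--99.

\bibitem{gbp} P. Grassberger, R. Badii and A. Politi,
Scaling laws for invariant measures on hyperbolic and nonhyperbolic attractors,
{\it J. Stat. Phys.}, {\bf 51} (1988), 135--178.

\bibitem{goy} C. Grebogi, E. Ott and J. Yorke,
Unstable periodic orbits and the dimensions of multifractal chaotic attractors,
{\it Phys. Rev. A}, {\bf 37} (1988), 1711--1724.

\bibitem{hen} M. H\'enon,
A two-dimensional mapping with a strange attractor,
{\it Comm. Math. Phys.}, {\bf 50} (1976), 69--77.

\bibitem{hunt} B. Hunt,
Maximum local Lyapunov dimension bounds the box dimension of chaotic attractors,
{\it Nonlinearity}, {\bf 9} (1996), 845--852.

\bibitem{kato} H. Kato,
Continuum-wise expansive homeomorphisms,
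{\it Canad. J. Math.}, {\bf 45} (1993), 576--598.

\bibitem{km} A. Katok and L. Mendoza,
Dynamical systems with nonuniformly hyperbolic behavior,
supplement to A. Katok and B. Hasselblatt, {\it Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{koz} O. Kozlovski,
An integral formula for topological entropy of $C^\infty$ maps,
{\it Ergodic Theory Dynam. Systems}, {\bf 18} (1998), 405--424.

\bibitem{lptx} J. Li, W. Pan, Y. Tong and D. Xu,
Dimensions of surface repellers and attractors of non-linear planar IFSs,
arXiv:2608.30744.

\bibitem{mm} H. McCluskey and A. Manning,
Hausdorff dimension for horseshoes,
{\it Ergodic Theory Dynam. Systems}, {\bf 3} (1983), 251--260.

\bibitem{mpr} C. G. Moreira, M. J. Pacifico and S. Roma\~na Ibarra,
Hausdorff dimension, Lagrange and Markov dynamical spectra for geometric Lorenz attractors,
{\it Bull. Amer. Math. Soc.}, {\bf 57} (2020), 269--292.

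\bibitem{nad} S. Nadler,
{\it Continuum Theory: An Introduction}, Marcel Dekker, 1992.

\bibitem{pv} J. Palis and M. Viana,
On the continuity of Hausdorff dimension and limit capacity for horseshoes,
{\it Lecture Notes in Math.}, 1331, Springer, 1988, 150--160.

\bibitem{rue} D. Ruelle,
Ergodic theory of differentiable dynamical systems,
{\it Publ. Math. Inst. Hautes \'Etudes Sci.}, {\bf 50} (1979), 27--58.

\bibitem{tuc} W. Tucker,
A rigorous ODE solver and Smale's 14th problem,
{\it Found. Comput. Math.}, {\bf 2} (2002), 53--117.

\bibitem{wal} P. Walters,
{\it An Introduction to Ergodic Theory}, Springer, 1982.

\bibitem{yom} Y. Yomdin,
Volume growth and entropy,
{\it Israel J. Math.}, {\bf 57} (1987), 285--300.

\bibitem{young} L.-S. Young,
Dimension, entropy and Lyapunov exponents,
{\it Ergodic Theory Dynam. Systems}, {\bf 2} (1982), 109--124.

\end{thebibliography}
\end{document}
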